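\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\F{\mathbf{F}}
\def\Z{\mathbf{Z}}
\def\E{\mathbb{E}}
\def\PG{\operatorname{PG}}
\def\Tr{\operatorname{Tr}}
\numberwithin{equation}{section}

\begin{document}

\title[Blocking sets in large dimension]{Blocking sets in projective spaces of nearly quadratic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $n \leq cq^2/(\log q)^3$ then the points of the projective space $\PG(n,q)$, and those of the affine space $\F_q^n$, can be coloured red and blue so that no line is monochromatic. Equivalently, these spaces contain a set which meets every line and contains none. A random colouring reaches only $n \asymp q/\log q$. In particular, the finite field analogue of the two-colour van der Waerden number grows superexponentially. When $q$ is a power of two we give an explicit colouring for $n \leq cq^2/(\log q)^2$.
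\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction}

\section{Statement of results and earlier work}

Let $q$ be a prime power. By a \emph{blocking set} in $\PG(n,q)$ we mean a set of points which meets every line but contains no line. Such a set and its complement form a red/blue colouring with no monochromatic line. Write $b(q)$ for the largest $n$ for which $\PG(n,q)$ has a blocking set. Mazzocca and Tallini \cite{mt} pointed out that blocking sets cease to exist in large dimension. This is a case of the Graham--Leeb--Rothschild theorem \cite{glr}, and estimating $b(q)$ amounts to estimating the first nontrivial two-colour Ramsey number for vector spaces over $\F_q$. The upper bounds supplied by that theorem are enormous.

On the constructive side, blocking sets in planes go back to Richardson \cite{richardson}, and Beutelspacher and Eugeni \cite{be} constructed them in any given dimension once $q$ is large. One can also colour at random. A given line is then monochromatic with probability $2^{-q}$ and meets $O(q^n)$ other lines, so the local lemma of Erd\H{o}s and Lov\'asz \cite{el} gives
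\begin{equation}\label{random-bound}
b(q) \geq (1 - o(1))\frac{q}{\log_2 q}.
\end{equation}
I know of no lower bound of larger order in the literature. The opposite regime, in which $q$ is fixed and the number of colours grows, is studied in \cite{bcr}.

The space in \eqref{random-bound} has $2^{(1+o(1))q}$ points, so that bound is the counterpart of the classical exponential lower bound for van der Waerden numbers. Erd\H{o}s's question of whether those numbers grow superexponentially was answered very recently, by Fox and Hunter \cite{fox-hunter} for three colours and in \cite{openai} for two. Our main result gives a positive answer to the corresponding question for lines over a finite field. It shows that the dimension in \eqref{random-bound} can almost be squared.

\begin{theorem}\label{main}
There is an absolute constant $c > 0$ such that, whenever $1 \leq n \leq cq^2/(\log q)^3$, both $\F_q^n$ and $\PG(n,q)$ have red/blue colourings with no monochromatic line. Thus $b(q) \gg q^2/(\log q)^3$.
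\end{theorem}

In particular there are two-colourable spaces with $\exp(q^{2-o(1)})$ points. In characteristic two we can save a logarithm and dispense with all random choices.

\begin{theorem}\label{char-two}
Let $q = 2^h$ with $h \geq 5$, and let $1 \leq n \leq q^2/(8h^2)$. Then $\F_q^n$ and $\PG(n,q)$ have explicit red/blue colourings with no monochromatic line.
\end{theorem}

These theorems do not determine the order of growth of $b(q)$, since we prove no upper bound for general colourings.

\section{Overview and plan of the paper}

\subsection{Discussion}

We will choose a map $\Phi : \F_q^n \rightarrow \F_q^m$ and give each level set of $\Phi$ a random colour. Unions of randomly chosen level sets appear in the work of Green \cite{green} and Hunter \cite{hunter} on off-diagonal van der Waerden numbers, the level sets there being spheres or ellipsoids in the manner of Behrend \cite{behrend}.

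Whether a line $\ell$ is monochromatic now depends only on its image $\Phi(\ell)$. If there are $K$ possible images, each with at least $v$ points, then a union bound succeeds when $K < 2^{v-1}$. So we want images which are large, but far less numerous than the lines themselves. Here are three attempts.\vspace*{6pt}

\emph{Example 1.} The norm form $N_D$ of $\F_{q^D}$ over $\F_q$ has degree $D$ in $D$ variables and no nontrivial zero. Its restriction to any line is therefore a polynomial of degree exactly $D$. Lin and Wolf \cite{lin-wolf} used forms of this kind in place of Behrend's sphere. As a choice of $\Phi$ it achieves little, since there are about $q^{D}$ possible restrictions and only about $q^{2D}$ lines.\vspace*{6pt}

\emph{Example 2.} Take $\Phi = N_1(x_1) + N_2(x_2) + \dots + N_D(x_D)$, where $x_j \in \F_q^j$. On any line, the last block which varies contributes a term that nothing else can cancel. Distinct degrees are used in the same way, with blocks of one variable, by Gabizon and Raz \cite{gabizon-raz}. The dimension is now about $D^2/2$, yet there are still at most $q^{D+1}$ restrictions. The trouble is that the obvious lower bound for the number of values of a polynomial of degree $D$ is only $q/D$. With this the union bound requires $D^2 \log q \ll q$, and we are back at \eqref{random-bound}.\vspace*{6pt}

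\emph{Example 3.} Use $m$ sums like that of Example 2 at once, with the degrees in the $i$th sum increased by $a_i$. On a line we then see polynomials $f_1,\dots, f_m$ of degrees $u + a_1,\dots, u + a_m$, for some $u$. Every product of the $f_i$ is a function on $\Phi(\ell)$, and products of different degrees below $q$ are linearly independent. Hence $|\Phi(\ell)|$ is at least the number of integers below $q$ in the semigroup generated by the $u + a_i$. With only $m \asymp \log q$ well-chosen shifts this number is $\gg q$. The union bound then allows $D \asymp q/(\log q)^2$, and so dimension $\asymp q^2/(\log q)^4$.\vspace*{6pt}

In Example 3 the same block of variables is fed to all $m$ sums. We recover a factor of order $m$ by feeding them the symbols of a Reed--Solomon codeword instead. The cost is that on a given line we control only about half of the degrees, so the shifts must be chosen in such a way that any half of them will do.

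\subsection{Plan of the paper}

It is no harder to work with $r$ colours, and we prove the following statement.

\begin{theorem}\label{main-r}
Let $r \geq 2$ be an integer, and suppose that $q \geq 2^{20} r (\log q)^2$. If
\[ 1 \leq n \leq 2^{-40} \frac{q^2}{r^2 (\log q)^3}, \]
then there is an $r$-colouring of $\F_q^n$ in which every line contains all $r$ colours.
\end{theorem}

The parameters are fixed in Section \ref{notation-sec} and the map $\Phi$ is defined in Section \ref{map-sec}. In Section \ref{colour-sec} we deduce Theorems \ref{main-r} and \ref{main} from two propositions, one about the shifts and one about the size of $\Phi(\ell)$. These are proved in Sections \ref{shift-sec} and \ref{image-sec}. Section \ref{two-sec} contains the proof of Theorem \ref{char-two}, which needs only Lemmas \ref{norm-lem} and \ref{proj-lem}.

\subsection{Further remarks}

The exponent $2$ is as far as this method goes. Suppose that $\Phi$ consists of $m$ polynomials of degree at most $\Delta$, and that $n > m\Delta(\Delta+1)/2$. By the Chevalley--Warning theorem their homogeneous parts of positive degree have a common zero $y \neq 0$, and then $\Phi$ is constant on the line through $0$ and $y$. On the other hand, a union bound over all $m$-tuples of polynomials of degree at most $\Delta$ needs $m\Delta \log q \ll q$. Together these restrict us to $n \ll q^2/(\log q)^2$.

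\begin{question}
Is $b(q) = q^{2 + o(1)}$?
\end{question}

\section{Notation and parameters}\label{notation-sec}

We write $\F = \F_q$ and $[m] = \{1,\dots, m\}$. Logarithms without a subscript are natural, and implied constants are absolute. A line in $\F^n$ is a set $\{x + ty : t \in \F\}$ with $y \neq 0$. Degrees are those of formal polynomials. We often use the fact that distinct polynomials in $\F[t]$ of degree less than $q$ define distinct functions on $\F$.

Until the end of Section \ref{image-sec}, $q$ and $r$ are as in Theorem \ref{main-r}, and
\begin{equation}\label{params}
m := 4 \lceil 3 \log q \rceil, \qquad D := \Big\lfloor \frac{2^{-20} q}{r (\log q)^2} \Big\rfloor.
\end{equation}
The hypothesis on $q$ forces $q > 2^{19}$ and $D \geq 1$. It follows that
\begin{equation}\label{param-facts}
12 \log q \leq m \leq 16 \log q \leq q, \qquad mD \log q \leq 2^{-16} q/r,
\end{equation}
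and, since $\lfloor z \rfloor \geq z/2$ for $z \geq 1$, that
\begin{equation}\label{dim-bound}
n_0 := \tfrac{1}{2} m D^2 \geq 2^{-40}\frac{q^2}{r^2 (\log q)^3}.
\end{equation}

\part{The colouring}

\section{A polynomial map}\label{map-sec}

\subsection{Norm forms}

The following lemma is standard and holds for every $q$.

\begin{lemma}\label{norm-lem}
Let $u \geq s \geq 1$ be integers. There is a homogeneous polynomial $N_{u,s} \in \F[X_1,\dots, X_s]$ of degree $u$ such that, for all $x, y \in \F^s$, the polynomial $N_{u,s}(x + ty) \in \F[t]$ has degree exactly $u$ if $y \neq 0$, and is constant if $y = 0$.
\end{lemma}

\begin{proof}
Take $\omega_1,\dots, \omega_s \in \F_{q^u}$ linearly independent over $\F$, and put
\[ N_{u,s}(X) := \prod_{e = 0}^{u-1} \big( \omega_1^{q^e} X_1 + \dots + \omega_s^{q^e} X_s \big). \]
Raising coefficients to the $q$th power permutes the factors, so the product has coefficients in $\F$. The coefficient of $t^u$ in $N_{u,s}(x + ty)$ is $N_{u,s}(y)$. This is the norm of $\sum_i \omega_i y_i$, and so it is nonzero when $y \neq 0$.
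\end{proof}

\subsection{A code}

Let $V := (\F^D)^{m/2}$. Since $m \leq q$, we may fix distinct elements $\lambda_1,\dots, \lambda_m$ of $\F$. For $i \in [m]$ define a linear map $\pi_i : V \rightarrow \F^D$ by
\[ \pi_i(v_0,\dots, v_{m/2-1}) := \sum_{s = 0}^{m/2-1} \lambda_i^s v_s. \]
If $v \neq 0$ then some coordinate of $\sum_s \lambda^s v_s$ is a nonzero polynomial in $\lambda$ of degree at most $m/2 - 1$. Therefore
\begin{equation}\label{code}
\# \{ i \in [m] : \pi_i(v) \neq 0\} \geq \tfrac{1}{2}m + 1 \qquad \text{for all } v \in V \setminus \{0\}.
\end{equation}

\subsection{The shifts}

We now state the property required of the shifts. The proof is in Section \ref{shift-sec}.

\begin{proposition}\label{shift-prop}
There are $a_1,\dots, a_m \in \{0,1,\dots, D-1\}$ with the following property. Let $u$ be an integer with $D \leq u < 2D$, let $I \subset [m]$ have size $\frac{1}{2}m + 1$, and let $i_0 := \min I$. Then the sums
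\[ \sum_{i \in J} (u + a_i), \qquad J \subset I \setminus \{i_0\}, \]
occupy more than $2^{-9}D$ residue classes modulo $u + a_{i_0}$.
\end{proposition}

\subsection{Definition of the map}

Fix shifts as in Proposition \ref{shift-prop}. Identify $\F^{n_0}$ with $V^D$, and write its elements as $x = (x_0,\dots, x_{D-1})$ with $x_j \in V$. Define $\Phi = (\Phi_1,\dots, \Phi_m) : \F^{n_0} \rightarrow \F^m$ by
\begin{equation}\label{phi-def}
\Phi_i(x) := \sum_{j = 0}^{D-1} N_{D + j + a_i,\, D}\big(\pi_i(x_j)\big).
\end{equation}
Each $\Phi_i$ is a polynomial of degree less than $3D$.

\section{The colouring. Deduction of the main theorem}\label{colour-sec}

Let $\mathcal{G}$ be the family of all sets $\Phi(\ell)$, where $\ell$ is a line in $\F^{n_0}$. If $\ell = \{x + ty : t \in \F\}$ then $\Phi(\ell)$ is determined by the $m$ polynomials $\Phi_i(x + ty) \in \F[t]$, each of which has degree less than $3D$. Hence
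\begin{equation}\label{few}
|\mathcal{G}| \leq q^{3mD}.
\end{equation}
The other fact we need is proved in Section \ref{image-sec}.

\begin{proposition}\label{image-prop}
Every set in $\mathcal{G}$ has at least $2^{-13} q$ elements.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main-r}, assuming Propositions \ref{shift-prop} and \ref{image-prop}]
Choose a function $\chi : \F^m \rightarrow [r]$ uniformly at random, and give $x \in \F^{n_0}$ the colour $\chi(\Phi(x))$. By Proposition \ref{image-prop}, the probability that $\chi$ omits a given colour on a given member of $\mathcal{G}$ is at most
\[ (1 - 1/r)^{2^{-13} q} \leq \exp(-2^{-13} q/r). \]
Since $r \leq q \leq q^{mD}$, it follows from \eqref{few} and \eqref{param-facts} that the number of choices of a colour and a member of $\mathcal{G}$ is at most
\[ q^{4mD} \leq \exp(2^{-14} q/r). \]
So with positive probability $\chi$ takes all $r$ values on every member of $\mathcal{G}$, and then every line of $\F^{n_0}$ contains all $r$ colours. By \eqref{dim-bound} we have $n \leq n_0$, and we finish by restricting to a subspace of dimension $n$.
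\end{proof}

The passage to projective space is elementary and valid for every $q$.

\begin{lemma}\label{proj-lem}
If $\F^n$ has an $r$-colouring in which every line contains all $r$ colours, then so does $\PG(n,q)$.
\end{lemma}

\begin{proof}
Represent each point of $\PG(n,q)$ by the vector $(z_0,\dots, z_n)$ whose first nonzero coordinate is $1$. The points for which that coordinate is $z_i$ form a copy $C_i$ of $\F^{n-i}$. Colour $C_i$ by restricting the given colouring to a subspace of dimension $n - i$. A projective line is spanned by two such vectors $v \in C_i$ and $w \in C_{i'}$ with $i < i'$. It contains the points $v + tw$, $t \in \F$, and these form an affine line in $C_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
All but finitely many $q$ satisfy $q \geq 2^{21} (\log q)^2$. For these, apply Theorem \ref{main-r} with $r = 2$ and then Lemma \ref{proj-lem}. Choose $c \leq 2^{-42}$ so small that $cq^2/(\log q)^3 < 1$ for the remaining $q$. For those there is no $n$ to consider, and $b(q) \geq 1$ trivially.
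\end{proof}

\emph{Remark.} Under the hypotheses of Theorem \ref{main-r} we have in fact partitioned $\PG(n,q)$ into $r$ blocking sets.

\part{Images of lines}

\section{Choosing the shifts}\label{shift-sec}

We use a doubling argument for random subset sums, of the type going back to Erd\H{o}s and R\'enyi \cite{er}. Since we ask for only a small proportion of the residues, the failure probability is small enough to be summed over all $I$.

\begin{proof}[Proof of Proposition \ref{shift-prop}]
Choose $a_1,\dots, a_m$ independently and uniformly from $\{0,1,\dots, D-1\}$. Fix $u$ and $I = \{i_0 < i_1 < \dots < i_{m/2}\}$. Condition on $a_{i_0}$ and put $M := u + a_{i_0}$, so that $M \geq D$. Define subsets of $\Z/M\Z$ by
\[ X_0 := \{0\}, \qquad X_s := X_{s-1} \cup (X_{s-1} + u + a_{i_s}) \quad (1 \leq s \leq m/2). \]
The conclusion fails for the pair $(u, I)$ exactly when $|X_{m/2}| \leq 2^{-9} D$.

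Call step $s$ \emph{bad} if $|X_{s-1}| \leq 2^{-9} D$ and $|X_s| < \frac{3}{2}|X_{s-1}|$. Condition on $a_{i_0},\dots, a_{i_{s-1}}$, and suppose that $X := X_{s-1}$ has at most $2^{-9}D$ elements. As $M \geq D$, the variable $u + a_{i_s}$ falls in any given class modulo $M$ with probability at most $1/D$. Thus
\[ \E\, |X \cap (X + u + a_{i_s})| \leq |X|^2/D \leq 2^{-9} |X|. \]
The step is bad only if this intersection has more than $\frac{1}{2}|X|$ elements. By Markov's inequality, therefore, step $s$ is bad with conditional probability at most $2^{-8}$, whatever happened before it. It follows that any specified set of $m/4$ steps are all bad with probability at most $2^{-2m}$.

Suppose that $|X_{m/2}| \leq 2^{-9}D$. Then each step which is not bad multiplies the size of the set by at least $\frac{3}{2}$. Since $D \leq q$, the number of such steps is at most
\[ \frac{\log q}{\log (3/2)} \leq 3 \log q \leq \frac{m}{4}. \]
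Hence at least $m/4$ of the $m/2$ steps are bad, an event of probability at most $2^{m/2} \cdot 2^{-2m}$.

There are at most $2^m D$ pairs $(u, I)$. The probability that the conclusion fails for some pair is therefore at most
\[ 2^{-m/2} D \leq 2^{-6 \log q} q < 1. \qedhere \]
\end{proof}

\section{Every line has a large image}\label{image-sec}

We begin with the linear algebra from Example 3.

\begin{lemma}\label{semigroup-lem}
Let $(f_i)_{i \in I}$ be a finite family of nonconstant polynomials in $\F[t]$, and let $\Sigma$ be the set of non-negative integer combinations of their degrees. Then the map $t \mapsto (f_i(t))_{i \in I}$ takes at least $|\Sigma \cap [0,q)|$ values on $\F$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of values. The functions $\F \rightarrow \F$ which factor through the map form a vector space of dimension $|\Gamma|$, and this space contains every product of the $f_i$. For each $e \in \Sigma \cap [0,q)$ choose such a product of degree $e$. A nontrivial linear combination of the chosen products is a nonzero polynomial of degree less than $q$, and so is not the zero function. The chosen products are thus linearly independent, and there can be at most $|\Gamma|$ of them.
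\end{proof}

Next we identify the degrees which occur on a line.

\begin{lemma}\label{degree-lem}
Let $x, y \in \F^{n_0}$ with $y \neq 0$. There are an integer $u$ with $D \leq u < 2D$ and a set $I \subset [m]$ of size $\frac{1}{2}m + 1$ such that $\Phi_i(x + ty) \in \F[t]$ has degree exactly $u + a_i$ for every $i \in I$.
\end{lemma}

\begin{proof}
Let $k$ be the largest index with $y_k \neq 0$, and put $u := D + k$. By \eqref{code} there is a set $I$ of size $\frac{1}{2}m + 1$ such that $\pi_i(y_k) \neq 0$ for all $i \in I$. Fix $i \in I$. By \eqref{phi-def},
\[ \Phi_i(x + ty) = \sum_{j = 0}^{D-1} N_{D + j + a_i,\, D}\big(\pi_i(x_j) + t \pi_i(y_j)\big). \]
By Lemma \ref{norm-lem}, the terms with $j > k$ are constant, those with $j < k$ have degree less than $u + a_i$, and the term with $j = k$ has degree exactly $u + a_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{image-prop}]
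Let $\ell = \{x + ty : t \in \F\}$ be a line, and take $u$ and $I$ from Lemma \ref{degree-lem}. Let $\Sigma$ be the set of non-negative integer combinations of the numbers $u + a_i$, $i \in I$. By Lemma \ref{semigroup-lem},
\begin{equation}\label{image-lower}
|\Phi(\ell)| \geq |\Sigma \cap [0,q)|.
\end{equation}

Put $i_0 := \min I$ and $M := u + a_{i_0}$, so that $M < 3D$. By Proposition \ref{shift-prop}, more than $2^{-9}D$ classes modulo $M$ contain a sum
\[ \sigma = \sum_{i \in J} (u + a_i), \qquad J \subset I \setminus \{i_0\}. \]
By \eqref{param-facts}, every such sum satisfies $\sigma \leq \frac{3}{2} mD < q/2$. Any integer in $[q/2, q)$ congruent to $\sigma$ modulo $M$ is therefore $\sigma$ plus a non-negative multiple of $M$, and so lies in $\Sigma$.

Since $q \geq 6D > 2M$, each class modulo $M$ contains at least
\[ \Big\lfloor \frac{q}{2M} \Big\rfloor \geq \frac{q}{4M} \geq \frac{q}{12D} \]
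integers in $[q/2, q)$. Substituting into \eqref{image-lower}, we obtain
\[ |\Phi(\ell)| \geq 2^{-9} D \cdot \frac{q}{12 D} > 2^{-13} q. \qedhere \]
\end{proof}

The proofs of Theorems \ref{main-r} and \ref{main} are now complete.

\section{An explicit colouring in characteristic two}\label{two-sec}

When $q = 2^h$ the trace can take the place of the random function $\chi$, and a single sum as in Example 2 suffices. The degrees must be chosen so that the leading term survives when we take the trace.

\begin{proof}[Proof of Theorem \ref{char-two}]
Multiplication by $2$ permutes $\Z/(q-1)\Z$, which we identify with $\{0,1,\dots, q-2\}$, in orbits whose sizes divide $h$. Let $\mathcal{J}$ consist of the least element of each orbit of size exactly $h$. Note that $0 \notin \mathcal{J}$.

If $j$ lies in a smaller orbit then $(2^e - 1) j \equiv 0 \pmod{q-1}$ for some $e \mid h$ with $e \leq h/2$. For each such $e$ this congruence has $2^e - 1$ solutions, so there are fewer than $2\sqrt{q}$ such $j$ in all. Since $q \geq 32$,
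\[ |\mathcal{J}| \geq \frac{q - 1 - 2\sqrt{q}}{h} \geq \frac{q}{2h}. \]
The elements of $\mathcal{J}$ are distinct positive integers, and so
\[ n_1 := \sum_{j \in \mathcal{J}} j \geq \frac{1}{2}|\mathcal{J}|^2 \geq \frac{q^2}{8h^2}. \]

Write elements of $\F^{n_1}$ as $x = (x_j)_{j \in \mathcal{J}}$ with $x_j \in \F^j$. Give $x$ the colour $\Tr (\Psi(x)) \in \F_2$, where
\[ \Psi(x) := \sum_{j \in \mathcal{J}} N_{j,j}(x_j), \qquad \Tr(z) := \sum_{s = 0}^{h-1} z^{2^s}. \]
Consider a line $\{x + ty : t \in \F\}$, and let $k \in \mathcal{J}$ be the largest index with $y_k \neq 0$. By Lemma \ref{norm-lem}, $\Psi(x + ty) = \sum_{i = 0}^k c_i t^i$ with $c_k \neq 0$. For $t \in \F$ we then have
\begin{equation}\label{trace-poly}
\Tr(\Psi(x + ty)) = \Tr(c_0) + \sum_{i = 1}^k \sum_{s = 0}^{h-1} c_i^{2^s} t^{\langle 2^s i \rangle},
\end{equation}
where $\langle 2^s i \rangle \in \{1,\dots, q-2\}$ is the residue of $2^s i$ modulo $q - 1$.

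Suppose that $\langle 2^s i\rangle = k$. Then $i$ is in the orbit of $k$, and $i \leq k$. As $k$ is the least element of its orbit, $i = k$; as that orbit has size $h$, $s = 0$. The right-hand side of \eqref{trace-poly} is thus a polynomial of degree less than $q$ in which $t^k$ has the nonzero coefficient $c_k$. It is not constant on $\F$, so the line contains both colours.

Restricting to a subspace of dimension $n$ gives the affine statement, and Lemma \ref{proj-lem} gives the projective one.
\end{proof}

\end{document}
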